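\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\oN}{\overline{N}}

\title{Handles, edge flips, and the genus of graphs\\ of minimum degree $3n/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that, for sufficiently large $n$, the orientable and nonorientable genus of every $n$-vertex graph of minimum degree at least $3n/4$ equal their Euler lower bounds. For every large $n$, lowering the minimum degree by one makes this false. This answers a question of Mohar and Thomassen with the best possible degree condition. In particular, for large $n$, it extends the genus formula for the octahedral graphs to all complements of graphs of maximum degree at most $n/4-1$, and solves White's problem on Hamiltonian cycle complements. The same method gives the exact genus of dense random graphs.
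\end{abstract}

\section{Introduction}

Euler's formula bounds the genus of a graph from below in terms of its numbers of vertices and edges. For dense graphs, proofs that this bound is attained have relied on symmetry. The model is the Map Color Theorem~\cite{Ringel}, which treats the complete graphs one residue class at a time using current graphs.

Deleting even a few edges at each vertex has required new constructions. Jungerman and Ringel~\cite{JR} found triangular embeddings of the octahedral graphs $K_{2k}-kK_2$ for $k\not\equiv 2 \pmod 3$, and Sun~\cite{SunLadders} determined the genus in the remaining case. Sun also made progress on White's problem, which asks for the genus of $K_n-C_n$. Together with earlier work of Gross and Alpert, his constructions cover $n\equiv 0,9\pmod{12}$. He later determined the genus of $K_n$ minus an arbitrary matching for $n\equiv 0\pmod 6$~\cite{SunMatching}.

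Mohar and Thomassen~\cite{MT} asked whether density alone is enough: is there a constant $c<1$ such that every graph with $n$ vertices, minimum degree at least $cn$, and $m\equiv 3n \pmod 6$ edges triangulates an orientable surface? As discussed in~\cite{SunMatching}, this was open even for minimum degree $n-2$. Probabilistic methods apply without symmetry, but they have given the genus only approximately, as in the work of Archdeacon and Grable~\cite{AG} and R\"odl and Thomas~\cite{RT} on random graphs and of Jing and Mohar~\cite{JM} on general dense graphs. We answer the question and find the exact threshold.

\begin{theorem}\label{thm-main}
There is an $n_0$ such that every graph $G$ with $n\geq n_0$ vertices, $m$ edges, and minimum degree at least $3n/4$ has orientable and nonorientable genus
$$\gamma(G)=\left\lceil\frac{m-3n+6}{6}\right\rceil \quad\text{and}\quad \overline{\gamma}(G)=\left\lceil\frac{m-3n+6}{3}\right\rceil.$$
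For every $n\geq n_0$, both formulas fail for some graph of minimum degree $\lceil 3n/4\rceil-1$.
\end{theorem}

The degree condition is the one in Nash-Williams' conjecture on triangle decompositions, recently proved by Delcourt and Postle~\cite{DP}. We use their stability theorem for fractional decompositions, and our division of the extremal graphs into cases parallels theirs. A triangle decomposition does not itself give an embedding, because the faces around each vertex must form a single cycle. We control these cycles while building a nearly triangular embedding, and we incorporate the last edges using the handles and edge flips familiar from~\cite{Ringel,SunLadders,SunMatching}. Setting aside a random reserve of edges, with a structure that absorbs whatever is left of it, follows the scheme of refined absorption~\cite{DPrefined}. Our structure is built on a template of Montgomery~\cite{Montgomery}.

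Sections~\ref{sec-frames} and~\ref{sec-completion} prove a general theorem on completing partial embeddings. Sections~\ref{sec-good} and~\ref{sec-extremal} apply it, and Section~\ref{sec-bad} proves sharpness. We do not compute $n_0$, so the explicit constructions cited above are still needed for small graphs.

\section{Graph embeddings in surfaces}

For background, see Mohar and Thomassen~\cite{MT}. Graphs are simple, and each edge gives two opposite \emph{arcs}. We write $N(x_1,\dots,x_k)$ for a common neighborhood, and $\oN(x)$ for the complement of $N(x)$.

A \emph{face} is a closed walk $[x_1,\dots,x_k]$. Given a set of faces that uses no arc twice, the \emph{link} of a vertex $v$ is the digraph on $N(v)$ that contains $a\to b$ whenever $b,v,a$ are consecutive on a face. Thus $[v,a,b]$ contributes $a\to b$. The faces form a cellular orientable embedding of a connected graph exactly when every link is a spanning cycle. If every link is either a spanning cycle or acyclic, then the links extend to rotations, and the given faces belong to such an embedding. Its genus $g$ satisfies
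\begin{equation}\label{eq-euler}
6g=m-3n+6+\sum_{F}(|F|-3),
\end{equation}
where the sum is over all faces. The expressions in Theorem~\ref{thm-main} are the usual \emph{Euler lower bounds}, so we only have to construct embeddings.

We work with a sequence of graphs with $n\to\infty$, eventually a sequence of counterexamples, and pass to subsequences freely. Asymptotic estimates are uniform over all choices of vertices, edges and cycles. A graph or a set of faces is \emph{sparse} if each vertex lies on $o(n)$ of its edges or faces.

\subsection{Tools}

A \emph{fractional triangle decomposition} is a nonnegative weighting of the triangles of a graph in which each edge receives total weight 1. We need the following forms of three known results.

\begin{theorem}[Delcourt and Postle {\cite[Thm.\ 1.6]{DP}}]\label{thm-dp}
For every sufficiently small $\sigma>0$ there is an $\varepsilon>0$ such that any graph with $n$ vertices, minimum degree at least $(3/4-\varepsilon)n$, and no fractional triangle decomposition has at most $(3/8+\sigma)n^2$ edges and has a cut with at least $(1-\sigma)n^2/4$ edges.
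\end{theorem}

\begin{theorem}[Ehard, Glock, and Joos~\cite{EGJ}]\label{thm-egj}
Consider a 3-uniform hypergraph with maximum degree at most $\Delta$ and at most $\Delta^{10}$ hyperedges, in which any two vertices share at most one hyperedge. Specify at most $\Delta^{10}$ sets $W$ of hyperedges, each of size at least $\Delta^{3/2}$. Then, as $\Delta\to\infty$, some matching contains $(1+o(1))|W|/\Delta$ members of each $W$.
\end{theorem}

\begin{lemma}[Montgomery {\cite[Lemma 2.8]{Montgomery}}]\label{lem-template}
For every large $k$, there is a bipartite graph of maximum degree at most 40 with $3k$ \emph{slots} on one side, and $2k$ \emph{fixed} and $2k$ \emph{optional} vertices on the other, such that the fixed vertices together with any $k$ optional vertices can be matched perfectly to the slots.
\end{lemma}

We also use two standard facts. The first is that for every $\eta>0$ and all sufficiently large $s$, with probability at least $1-\eta$, the maximum cut of a random $s$-vertex induced subgraph, divided by $s^2$, is within $\eta$ of the corresponding ratio for the whole graph~\cite{GGR}. The second is \emph{supersaturation}: given $\Omega(n^3)$ ordered triples of vertices and a fixed $k$, there are $\Omega(n^{3k})$ triples of disjoint $k$-sets all of whose transversals are among the given triples. This follows from three applications of H\"older's inequality.

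A \emph{task} consists of boundedly many \emph{roots} and a family of \emph{candidates}. Each candidate is a configuration of bounded size that adds \emph{new vertices} and \emph{new edges} to the roots, where every new edge has a new endpoint. A family is \emph{ample} if it consists of $\Omega(n^k)$ configurations of one shape with $k$ new vertices. By the pigeonhole principle, boundedly many ample choices made in succession yield an ample family, since only an $o(1)$ proportion of the choices repeat a vertex.

A task is \emph{$\rho$-flexible} if, for every set of at most $\rho n$ vertices and every graph of maximum degree at most $\rho n$, some candidate has its new vertices outside that set and its new edges outside that graph. A task with an ample family is $\rho$-flexible for some constant $\rho>0$, and in fact half of the candidates qualify. The next lemma is a routine greedy argument (compare~\cite{BKLO}).

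\begin{lemma}\label{lem-greedy}
Suppose there are at most $\eta n^2$ tasks, all $\rho$-flexible, and each vertex is a root of at most $\eta n$ of them. Let $R$ be a graph of maximum degree at most $\rho n/2$. If $\eta$ is small enough in terms of $\rho$ and the size of the candidates, then we can choose a candidate for each task so that all new edges are distinct and outside $R$, and each vertex is in $O(\eta n)$ chosen candidates.
\end{lemma}
\begin{proof}
Choose the candidates in turn. Avoid $R$, the edges already chosen, and the $\lfloor\rho n\rfloor$ vertices that have been new most often. Any other vertex has been new $O(\eta n/\rho)$ times, so the chosen edges always have maximum degree $O(\eta n)\leq\rho n/2$.
\end{proof}

\section{Frames}\label{sec-frames}

Let $H$ be a graph on between $n/2$ and $n$ vertices, and let $\T$ be a family of triangles of $H$. A \emph{tetrahedron} is a copy of $K_4$ whose four triangles are in $\T$. Suppose that $E(H)$ is partitioned into a fixed number of \emph{classes}, each of size $\Omega(n^2)$, so that opposite edges of any tetrahedron are in the same class. For a set or weighting $z$ of edges, its \emph{vector} $\ell(z)$ lists its total in each class. Let $\mathcal V$ be the real span of the vectors $\ell(T)$, $T\in\T$. For a weighting $w$ of $\T$, put $\partial w(e)=\sum_{T\ni e}w(T)$.

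We use three kinds of configurations.
\begin{itemize}
\item A \emph{chain} from $g_0$ to $g_k$, where $k\geq2$, is a sequence of edges $g_0,\dots,g_k$ in which consecutive terms are opposite edges of a tetrahedron. The ends of $g_1,\dots,g_{k-1}$ are distinct new vertices.
\item A \emph{filling} of a directed cycle is an oriented triangulated disk with that boundary. A filling of a pair of directed cycles is an oriented triangulated annulus with those boundaries, in which no interior vertex is adjacent to both boundaries. (The two cycles may meet in $H$.) In either case, the triangles belong to $\T$, the interior vertices are distinct and new, and every triangle and every non-boundary edge contains an interior vertex.
\item A \emph{handle} is an annulus made of six triangles of $\T$ and bounded by two vertex-disjoint triangles of $\T$. Its vector is that of its six interior edges. This vector lies in $\mathcal V$, by counting the sides of the triangles.
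\end{itemize}
We call $(H,\T)$, with its classes, a \emph{frame} if it has the following properties.
\begin{enumerate}
\item[(F1)] Any two vertices have $\Omega(n)$ common neighbors, and every triangle of $\T$ lies in $\Omega(n)$ tetrahedra.
\item[(F2)] Any two edges of the same class are joined by an ample family of chains.
\item[(F3)] There is an antisymmetric real function $\omega$ on the arcs whose sum is $0$ around every triangle of $\T$ and is $0$ or $\pm1$ around every cycle of length at most 6. Each such cycle of sum $0$, and each pair of such cycles of sums $1$ and $-1$, has an ample family of fillings.
\item[(F4)] There is a weighting $w$ with $w(T)=\Theta(1/n)$ for every $T\in\T$ and $\partial w(e)=1+o(1)$ for every edge $e$.
\end{enumerate}
These properties survive the deletion of a sparse subgraph.

All four triangles of a tetrahedron have the same vector. Replacing the vertices of $T\in\T$ one at a time using (F1), we find $\Omega(n^3)$ triangles with vector $\ell(T)$. Supersaturation then gives $\Omega(n^6)$ octahedra which, after two opposite faces are removed, are handles with vector $2\ell(T)$. Let $h_1,\dots,h_s$ be the vectors that belong to $\Omega(n^6)$ handles each, and let $\Lambda$ be the lattice they generate. Thus $2\ell(T)\in\Lambda$ for all $T\in\T$, and $h_1+\dots+h_s$ is positive in every coordinate.

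Chains allow us to adjust weightings. The transfer across a single $K_4$ used here appears in Dross~\cite{Dross}.

\begin{lemma}\label{lem-correct}
Assume (F1) and (F2). There are constants $\alpha,K>0$ with the following property. If $H'$ is obtained from $H$ by deleting a graph of maximum degree at most $\alpha n$, and $z\colon E(H')\to\mathbb R$ satisfies $\ell(z)\in\mathcal V$, then $z=\partial u$ for a real weighting $u$ of the triangles of $\T$ in $H'$ with $\|u\|_\infty\leq K\|z\|_\infty/n$.
\end{lemma}
\begin{proof}
For small $\alpha$, each triangle vector still belongs to $\Omega(n^3)$ triangles of $H'$, and (F2) still holds. Giving equal weights of size $O(\|z\|_\infty/n)$ to triangles with equal vectors, we reduce to the case $\ell(z)=0$.

On a tetrahedron $abcd$, give weight $1/2$ to $abc$ and $abd$, and $-1/2$ to $acd$ and $bcd$. This gives total weight $1$ to $ab$, $-1$ to $cd$, and $0$ to the other edges. Summing along a chain from $e$ to $e'$ gives $1$ to $e$ and $-1$ to $e'$. Average this over an ample family of such chains, and multiply by $z(e)/|E|$, where $E$ is the class of $e$ in $H'$. The sum $u$ over all ordered pairs $e,e'$ in a common class satisfies $\partial u=z$. A chain of length $k$ contributes $O(\|z\|_\infty n^{-2k})$ to any triangle, and each triangle is involved in $O(n^{2k-1})$ such chains.
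\end{proof}

\section{Completing a partial embedding}\label{sec-completion}

Let $(H,\T)$ be a frame, where $H$ is a subgraph of a connected $n$-vertex graph $G$. A set $\PP$ of \emph{prescribed} faces in $G$ is \emph{admissible} if it satisfies the following.
\begin{enumerate}
\item[(P1)] It uses no arc twice, and it uses every arc outside $H$.
\item[(P2)] The link of each vertex outside $H$ is a spanning cycle. Each vertex of $H$ has an acyclic link and is incident with $o(n)$ arcs of $\PP$.
\item[(P3)] The sum of $\omega$ over the arcs of $H$ used by $\PP$ is $0$.
\item[(P4)] If $L\subseteq E(H)$ and $G-L$ has an orientable embedding whose faces are those of $\PP$ and triangles from $\T$, then $\ell(L)\in\Lambda$.
\end{enumerate}

\begin{theorem}\label{thm-complete}
If $\PP$ is admissible and $n$ is large, then $G$ has an orientable embedding whose faces are those of $\PP$ and triangles from $\T$.
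\end{theorem}
\begin{proof}
Fix a sufficiently small constant $p>0$. Constants implicit in $O(p)$ and $O(pn)$ do not depend on $p$. Let $P$ be the sparse graph of edges of $H$ used by $\PP$.

\medskip\noindent\emph{Step 1: the reserve.}
Independently place each edge of $H-P$ in $X$ with probability $p$, in $X'$ with probability $p$, and otherwise in neither. Call $[y,c,d]$ a \emph{port} for an oriented triangle $[y,a,b]$ of $\T$ if $d\neq b$, both $yabc$ and $yacd$ are tetrahedra, $ac,bc,ad\in X$, and $yc,yd,cd\in X'$. With high probability:
\begin{itemize}
\item $X\cup X'$ has maximum degree at most $3pn$;
\item any two vertices have $\Omega(n)$ common neighbors in $X$, and the families in (F3) remain ample when all new edges are required to lie in $X$;
\item every oriented triangle of $\T$ has $\Omega(n^2)$ ports at each of its vertices.
\end{itemize}
Indeed, each of these polynomially many counts, with $k$ new vertices, has expectation $\Omega(n^k)$. Each of the $O(n)$ edges at its roots affects it by $O(n^{k-1})$, and any other edge by $O(n^{k-2})$. McDiarmid's inequality therefore bounds each failure probability by $e^{-\Omega(n)}$. Fix such $X$ and $X'$.

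\medskip\noindent\emph{Step 2: the absorber.}
We first construct a graph $Z$ with $X\subseteq Z\subseteq H-P-X'$, maximum degree $O(pn)$, and $\ell(Z)\in\Lambda$. We also construct a family $\mathcal S$ of sets of six edges of $Z$, each with one of the vectors $h_i$, such that each edge lies in $O(1)$ of them and
\begin{equation}\label{eq-partition}
\text{if $M\subseteq X$ and $\ell(M)\in\Lambda$, then $Z-M$ can be partitioned into members of $\mathcal S$.}
\end{equation}
Choose an integer $K_0\geq1$ such that every $x\in\Lambda$ equals $\sum c_ih_i$ for some integers $c_i$ with $|c_i|\leq K_0\|x\|_1$. Put $t=2K_0|X|$ and $h=\sum h_i$. For each class, take the graph of Lemma~\ref{lem-template} with $k$ equal to the corresponding coordinate of $th$. The slots have total vector $3th$, so we can divide them into groups of six, with $3t$ groups of each vector $h_i$.

Identify the fixed and optional vertices with distinct edges of the appropriate classes. These edges form $Z$, so $\ell(Z)=4th$. The optional edges are to include $X$ and, outside $X$, $3t/2$ disjoint \emph{spare} sets of each vector $h_i$. There is room for these because $|X|\leq t/2$. Choose the edges of $Z-X$ by Lemma~\ref{lem-greedy}. Let $\mathcal S$ consist of the spare sets and all sets that can be matched onto a group of slots.

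Given $M$ as in \eqref{eq-partition}, write $\ell(M)=\sum c_ih_i$ with $|c_i|\leq t/2$, and remove $M$ and $t-c_i$ spare sets of each vector $h_i$. Exactly half of the optional edges of each class remain, so Lemma~\ref{lem-template} proves \eqref{eq-partition}.

A \emph{gadget} for $S\in\mathcal S$ consists of a handle with vector $\ell(S)$ on six new vertices, together with six chains joining the edges of $S$ bijectively to the interior edges of the handle. Gadgets are ample by (F2). Using Lemma~\ref{lem-greedy}, choose one for each $S$ so that their new edges are distinct and avoid $P\cup Z\cup X'$. These new edges form a graph $A$ of maximum degree $O(pn)$.

The \emph{absorber faces} of a gadget are the two boundary triangles of its handle, oriented as the boundary of the annulus, and, for each step $g_{i-1},g_i$ of each chain, the quadrilateral with diagonals $g_{i-1}$ and $g_i$, oriented arbitrarily. All absorber faces are edge-disjoint. In an embedding containing these faces, the gadget can be triangulated in two ways. When it is \emph{off}, each quadrilateral receives the diagonal $g_i$. When it is \emph{on}, each receives $g_{i-1}$, and the six final edges of the chains are used to attach the handle. Turning a gadget on adds exactly the edges of $S$ to the embedding.

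\medskip\noindent\emph{Step 3: a fractional solution.}
Let $H'=H-P-Z-A$. Call an arc \emph{free} if it is an arc of $H'$ or the reverse of an arc on an absorber face.

Each absorber face bounds one or two triangles of $\T$, so its reverse has an ample family of fillings by (F3). At least half of these have all their new edges in $H'$. Choose one of those at random for each face, and let $u(T)$ be the expected number of uses of the oriented triangle $T$. Each vertex lies on $O(pn)$ absorber faces, so $u(T)=O(1/n)$. Each reversed absorber arc receives total weight $1$, and the two arcs of any $e\in E(H')$ receive the same total weight $y(e)=O(p)$.

Let $w'$ be the restriction of the weighting in (F4) to the triangles of $H'$, and let $z=1-y-\partial w'$ on $E(H')$. Then $\|z\|_\infty=O(p)$ and
$$\ell(z)=\ell(H)-\ell(P)-\ell(Z)-\bigl(\ell(A)+\ell(y)\bigr)-\ell(\partial w').$$
The first two terms are within $o(n^2)$ of $\mathcal V$, and the third and last lie in $\mathcal V$. So does $\ell(A)+\ell(y)$: each absorber face, triangulated as in the off state, forms a triangulated sphere with its filling, and these spheres account for each edge of $A$ once.

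After changing $z$ by $o(1)$ on each edge, we may therefore apply Lemma~\ref{lem-correct}. Since $p$ is small, the corrected $w'$ is still $\Theta(1/n)$ on every triangle of $\T$ in $H'$, and now $\partial w'=1-y+o(1)$. Give this weight to both orientations of each triangle, and add $u$. We obtain a weighting $\vec w\leq C/n$ of oriented triangles of free arcs, for some constant $C$, in which every free arc receives total weight $1+o(1)$. Every port has weight $\Omega(1/n)$, and no triangle of positive weight has two edges on absorber faces.

\medskip\noindent\emph{Step 4: most of the faces.}
Let $q=\lfloor\log n\rfloor$. Give each arc $va$ of $H$ a uniformly random label $\lambda_v(a)\in\mathbb Z_q$, subject to $\lambda_v(b)=\lambda_v(a)+1$ whenever an absorber face contributes $a\to b$ to the link of $v$. These conditions tie the labels together in disjoint pairs. An oriented triangle is \emph{consistent} if it satisfies the same condition at all three of its vertices. A triangle of positive weight has six independent labels, so it is consistent with probability $q^{-3}$, even given the two labels on one of its edges.

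Retain each consistent triangle $T$ independently with probability $n\vec w(T)/C$, and put $\Delta=n/(Cq^3)$. With high probability:
\begin{itemize}
\item each free arc is in $(1+o(1))\Delta$ retained triangles;
\item each $[y,a,b]$ has $\Omega(n\Delta)$ retained ports;
\item at each vertex, each label occurs on $O(n/q)$ incident arcs.
\end{itemize}
These statements follow from McDiarmid's inequality. For the first, condition on the two labels of the edge, after which $O(n)$ independent variables each affect $O(1)$ triangles. For the second, $O(n)$ variables affect $O(n)$ ports each, and $O(n^2)$ variables affect $O(1)$ each.

Regard the retained triangles as a hypergraph on the free arcs. Apply Theorem~\ref{thm-egj} with $(1+o(1))\Delta$, specifying the set of triangles at each vertex and each set of ports. We get arc-disjoint triangles that miss $o(n)$ free arcs at each vertex and include $\Omega(n)$ ports for every $[y,a,b]$.

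Discard each of these triangles that has a label $0$. A discarded triangle at $v$ has a label $0$ or $\pm1$ on an edge at $v$, so each vertex loses only $O(n/q)$ triangles. Call the surviving triangles the \emph{bulk}. The bulk and the absorber faces together have acyclic links. Indeed, labels increase by one along these links, so a cycle would pass through a label $0$. The corresponding edge would lie on two faces, at least one of them in the bulk, which is impossible.

The faces of $\PP$ share no edge with these faces. Hence we can extend all the links to rotations of the graph consisting of $H'$, the absorber faces, and $\PP$. This graph is connected by (F1). Call the additional faces of the resulting embedding \emph{holes}. They use only arcs of $H$, with $o(n)$ at each vertex. By (P3), the sum of $\omega$ over all holes is $0$.

\medskip\noindent\emph{Step 5: filling the holes.}
Inside each hole $[x_1,\dots,x_k]$, draw a polygon with corners $y_1,\dots,y_k$, and join $x_i$ to $y_i$. Triangulate the polygon in a zigzag, so that its corners have bounded degree, and subdivide each of its sides and diagonals once. The hole is now divided into \emph{cells} of length 5 or 6.

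Assign vertices of $H$ first to the points $y_i$ and then to the subdivision points, so that the new edges are distinct edges of $X$. Each point needs at most two previously assigned neighbors, so Lemma~\ref{lem-greedy} applies with $\eta=o(1)$. In making each choice, we also avoid the boundedly many vertices already on a cell with that point. Then the cells are cycles of $H$, they form a sparse family, and the sum of $\omega$ over them is $0$.

Pair the cells of sum $1$ with those of sum $-1$. By Lemma~\ref{lem-greedy} again, we can fill these pairs and the remaining cells with a sparse family of triangles, using fresh edges of $X$.

\medskip\noindent\emph{Step 6: repairing the links.}
Step 5 only lengthens the original link cycle at each vertex. However, each use of a vertex $y$ as a point inside a hole has created an \emph{extra} cycle in the link of $y$. Each extra cycle involves at least three triangles from Step 5, and each triangle is involved in at most three extra cycles. By Hall's theorem, we can assign to each extra cycle its own triangle $[y,a,b]$ contributing to it.

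For each such triangle, choose a port $[y,c,d]$ in the bulk, and replace these two faces by
$$[y,a,d],\quad [y,c,b],\quad [a,b,c],\quad [a,c,d].$$
These are triangles of $\T$. They use the six old arcs and both arcs of each of $ac,bc,ad\in X$. At $y$, the pair $a\to b$, $c\to d$ becomes $a\to d$, $c\to b$, which merges the extra cycle into the original one. At each of $a,b,c,d$, one arc of the link is subdivided.

To make these choices compatibly, regard $yc,yd,ac,bc,ad$ as the new edges of a task with roots $y,a,b$. Each of these edges contains a root. There are $\Omega(n)$ candidates, with distinct $c$ and distinct $d$, so the task is $\rho$-flexible for a constant $\rho$. Lemma~\ref{lem-greedy} thus gives choices that use fresh edges of $X$. No port is used twice, since two uses would share a new edge. After the replacements, every link is a single cycle.

\medskip\noindent\emph{Step 7: absorption.}
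Let $M\subseteq X$ be the set of reserve edges used in Steps 5 and 6. With every gadget off, we have an embedding of $G-(Z-M)$ whose faces are those of $\PP$ and triangles from $\T$. By (P4), $\ell(Z-M)\in\Lambda$, so $\ell(M)\in\Lambda$. Partition $Z-M$ as in \eqref{eq-partition}, and turn on the gadgets of the sets in this partition.
\end{proof}

\subsection{Crosscaps and remainders}\label{sec-crosscaps}

To reach the orientable Euler bound, let $\beta=0$ and choose $r\in\{0,\dots,5\}$ such that $6$ divides $m+r-3n+6$. To reach the nonorientable bound, choose $r\in\{0,1,2\}$ such that $3$ divides this number, and let $\beta\in\{1,2\}$ have the same parity as the quotient. In both cases, $6$ divides $m+r-3n+6-3\beta$.

By supersaturation, a frame contains $\beta$ disjoint copies of $K_{3,3,3}$ whose triangles all lie in $\T$. Label each copy $x_0,\dots,x_8$ so that its parts are the residue classes modulo 3. The triangles $x_ix_{i+1}x_{i+2}$, $i\in\mathbb Z_9$, form a M\"obius band bounded by the 9-cycle $[x_0,x_2,x_4,\dots,x_7]$. The sum of $\omega$ on this cycle is $0$, because the triangles of $K_{3,3,3}$ form a simply connected complex.

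Whenever we apply Theorem~\ref{thm-complete}, we delete the nine interior edges of each band from $G$ and $H$, and put its boundary in $\PP$. If $r>0$, we also put a cycle of length $3+r$, disjoint from the bands, in $\PP$. All other prescribed faces will be triangles. By \eqref{eq-euler}, any embedding as in (P4) has
$$6g=m+r-3n+6-3\beta-|L|,$$
and hence
\begin{equation}\label{eq-six}
|L|\equiv0\pmod 6.
\end{equation}
When $L$ is empty, gluing the bands back in gives an embedding of the original graph that attains the desired Euler bound. It therefore suffices to find a frame and an admissible $\PP$ of this form.

\begin{proposition}\label{prop-oneclass}
If $G$, with all of its triangles, a single class, and $\omega=0$, is a frame, then for large $n$ it attains both Euler bounds.
\end{proposition}
\begin{proof}
Prescribe only the faces just described. Here $\Lambda=6\mathbb Z$, so (P4) is \eqref{eq-six}.
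\end{proof}

\section{The good news: nonextremal graphs}\label{sec-good}

Now suppose that $G$ has minimum degree at least $3n/4$, so that $|\oN(x)|\leq n/4$ for every vertex $x$. Call the sequence \emph{extremal} if $m\leq(3/8+o(1))n^2$ and $G$ has a cut with $(1/4-o(1))n^2$ edges. After passing to a subsequence, either it is extremal, or there is a small constant $\sigma>0$ such that
\begin{equation}\label{eq-far}
m\geq(3/8+3\sigma)n^2\quad\text{or every cut has at most $(1/4-3\sigma)n^2$ edges.}
\end{equation}
In this section we assume \eqref{eq-far} and verify the hypothesis of Proposition~\ref{prop-oneclass}. Any three vertices have at least $n/4$ common neighbors, which gives (F1).

We will use the following observation twice. Since $G$ has at most $n^2/8$ non-edges, it is extremal if its vertices can be divided into two sets of size $n/2+o(n)$ that together contain $(1/8-o(1))n^2$ non-edges.

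\begin{lemma}
Property (F3) holds with $\omega=0$.
\end{lemma}
\begin{proof}
A 3-cycle is filled by any common neighbor. A 4-cycle $abcd$ is filled by a common neighbor, and also by an edge from $N(a,b,c)$ to $N(a,d,c)$, or by an edge from $N(b,a,d)$ to $N(b,c,d)$.

Suppose that, along a subsequence, there are 4-cycles with $o(n)$ common neighbors and $o(n^2)$ edges of both kinds. Then, up to $o(n)$ vertices, the sets $\oN(a),\oN(b),\oN(c),\oN(d)$ partition the vertex set into quarters, and each is the common neighborhood of the other three vertices of the cycle. There are thus $o(n^2)$ edges between $\oN(b)$ and $\oN(d)$, and between $\oN(a)$ and $\oN(c)$. This makes the subsequence extremal, contrary to \eqref{eq-far}.

Finally, a common neighbor of $x_1,x_3,x_4$ divides a cycle $x_1\dots x_k$, for $k=5,6$, into a triangular face, a 4-cycle, and a $(k-1)$-cycle.
\end{proof}

\begin{lemma}
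Property (F2) holds with a single class.
\end{lemma}
\begin{proof}
Define a graph $\Gamma$ on $E(G)$ by joining opposite edges of each $K_4$. The common neighborhood of an edge has at least $n/2$ vertices and induces minimum degree at least $n/4$, so $\Gamma$ has minimum degree at least $n^2/16$. We claim that every partition of $E(G)$ into two sets of size at least $n^2/32$ is crossed by $\Omega(n^4)$ edges of $\Gamma$.

Otherwise, along a subsequence, we can color $E(G)$ with two colors, each used at least $n^2/32$ times, so that only $o(n^4)$ edges of $\Gamma$ join different colors. All but $o(n^2)$ edges of $G$ are then \emph{typical}, meaning that their common neighborhood spans $o(n^2)$ edges of the other color.

There are $\Omega(n^3)$ two-colored paths of length 2 in $G$. If not, almost every vertex would have almost all of its edges in one color. This would divide the vertices into two sets of size $\Omega(n)$ with $o(n^2)$ edges between them, contrary to the minimum degree. A two-colored path together with any common neighbor of its three vertices contains a two-colored triangle. Hence there are $\Omega(n^3)$ two-colored triangles, and they lie in $\Omega(n^4)$ copies of $K_4$. Choose such a copy in which all edges are typical and opposite edges have equal colors. All four of its triangles are two-colored.

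The common neighborhood of each of these triangles spans $o(n^2)$ edges. By the minimum degree, it has at most $n/4+o(n)$ vertices. It follows that the non-neighborhoods of the four vertices partition the vertex set into quarters, up to $o(n)$ vertices, and that each quarter spans $o(n^2)$ edges. The subsequence is extremal, and this contradiction proves the claim.

Fix an edge $e$, and let $S_1$ be its neighborhood in $\Gamma$. Form $S_{i+1}$ from $S_i$ by adding all edges with at least $cn^2$ neighbors in $S_i$, where $c$ is a small constant. By the claim, $\Omega(n^2)$ edges are added at each step until fewer than $n^2/32$ remain outside, which takes $O(1)$ steps. At that point, every edge $e'$ has at least $n^2/32$ neighbors in $S_i$. By induction and the pigeonhole principle, $\Gamma$ has $\Omega(n^{2k-2})$ walks of length $k$ from $e$ to $e'$ for some bounded $k\geq2$. Almost all of them are chains.
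\end{proof}

The last property comes from Theorem~\ref{thm-dp}, by averaging over small subgraphs.

\begin{lemma}\label{lem-weights}
Property (F4) holds.
\end{lemma}
\begin{proof}
Take $\varepsilon$ from Theorem~\ref{thm-dp} and $K$ from Lemma~\ref{lem-correct}. Put $c=\min(\varepsilon,\sigma)/2$ and $\eta=c/(2K)$. Let $w_0$ give weight $c/n$ to every triangle. Delete each edge $e$ independently with probability $\partial w_0(e)\leq c$, and let $G'$ be the subgraph induced on a random $s$-set, where $s$ is a large constant.

Condition on a given edge belonging to $G'$, which affects only two of its vertices. By Chernoff bounds and the sampling of maximum cuts, the following holds with probability at least $1-\eta$. The graph $G'$ has minimum degree at least $(3/4-\varepsilon)s$, and it either has more than $(3/8+\sigma)s^2$ edges or has maximum cut less than $(1-\sigma)s^2/4$. In that event it has a fractional triangle decomposition.

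Choose such a decomposition whenever one exists, and use the zero weighting otherwise. Let $w_1$ be its expectation, divided by the probability that the $s$-set contains a given pair. Then $0\leq w_1\leq(s-2)/(n-2)$, and
$$1-\eta\leq\partial(w_0+w_1)(e)\leq1$$
for every edge $e$. Lemma~\ref{lem-correct} makes all of these totals exactly 1 while changing each weight by at most $c/(2n)$.
\end{proof}

This proves the genus formulas under assumption \eqref{eq-far}.

\section{The bad news: large cuts}\label{sec-bad}

A triangle uses either zero or two edges of a cut. Call it \emph{uncut} in the first case. Counting the sides of the cut edges gives the following.

\begin{proposition}\label{prop-cut}
In a triangular embedding of a graph with $m$ edges, a cut with $c$ edges leaves exactly $2m/3-c$ faces uncut.
\end{proposition}

Thus a graph with a triangular embedding cannot have more than two thirds of its edges in a cut. The same obstruction applies to triangle decompositions, and the joins used for that problem (see~\cite{DP}) prove the second part of Theorem~\ref{thm-main}.

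\begin{proposition}\label{prop-sharp}
For every large $n$, there is a graph of minimum degree $\lceil3n/4\rceil-1$ for which both $2\gamma$ and $\overline\gamma$ are at least $(m-3n+6)/3+n/24-1$.
\end{proposition}
\begin{proof}
Start with $K_{\lfloor n/2\rfloor,\lceil n/2\rceil}$. Add edges within its sides until every degree is $\lceil3n/4\rceil-1\leq(3n-1)/4$, except that one vertex on each side may have degree one larger. Then $m\leq n(3n-1)/8+1$, so
$$\frac{m-3n+6}{3}\leq \frac{n^2}{8}-n-\frac{n}{24}+\frac73.$$
The bipartite subgraph has no face shorter than 4, so by Euler's formula both $2\gamma$ and $\overline\gamma$ are at least $\lfloor n^2/4\rfloor/2-n+2\geq n^2/8-n+15/8$.
\end{proof}

\section{Good news at the threshold: extremal graphs}\label{sec-extremal}

It remains to treat an extremal sequence with minimum degree at least $3n/4$. We may add $r$ edges to $G$ without changing the Euler bound in question, so we assume that $r=0$. In particular, $3$ divides $m$. Proposition~\ref{prop-cut} dictates the number of uncut faces, and we will prescribe all of them in advance.

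\subsection{The frame}

Fix a cut with $(1/4-o(1))n^2$ edges, and call its \emph{sides} $V_1$ and $V_2$. There is a set $U$ of $o(n)$ \emph{exceptional} vertices such that every other vertex, called \emph{ordinary}, has $o(n)$ non-neighbors on the opposite side and $n/4+o(n)$ neighbors on its own side.

\begin{lemma}
After passing to a subsequence and enlarging $U$ by $o(n)$ vertices, the graph on the ordinary vertices of each side is of one of the following kinds.
\begin{itemize}
\item \emph{Generic}: any two vertices, possibly equal, are joined by $\Omega(n^2)$ walks of length 3.
\item \emph{Bipartite}: it has two halves of size $n/4+o(n)$, and the edges within the halves form a sparse graph.
\item \emph{Split}: it has two halves of size $n/4+o(n)$, and the edges between the halves form a sparse graph.
\end{itemize}
\end{lemma}
\begin{proof}
Let $W$ be the set of ordinary vertices of the side. If it is not generic, two of its vertices have neighborhoods $S,S'\subseteq W$ with $o(n^2)$ edges between them. Up to $o(n)$ vertices, almost every vertex of $S$ then has neighborhood $W\setminus S'$ in $W$, and almost every vertex of $S'$ has neighborhood $W\setminus S$. If $|S\cap S'|=\Omega(n)$, then $S$ and $S'$ nearly coincide, and almost all edges join $S$ to $W\setminus S$. If $|S\cap S'|=o(n)$, then almost no edges do. Move the vertices that deviate from this pattern into $U$.
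\end{proof}

The \emph{parts} are the halves and the generic sides. The edges of the sparse graphs in the lemma are \emph{stray}. Let $H$ consist of the ordinary vertices and the non-stray edges between them, and let $H_i$ be its restriction to $V_i$. Let $\T$ consist of the triangles of $H$ that meet both sides. A tetrahedron then has two vertices on each side.

The edges of $H_1\cup H_2$ form one class. If at most one side is bipartite, classify the cut edges by the pair of components of $H_1$ and $H_2$ that they join. If both sides are bipartite, call the parts $W_0,W_1\subseteq V_1$ and $W_2,W_3\subseteq V_2$, indexed by the Klein four-group. In this case, an edge between $W_i$ and $W_{i+j}$ has class $j$, for $j=1,2,3$.

If both sides are split, write $A,C\subseteq V_1$ and $B,D\subseteq V_2$ for the parts. Put $\omega=1/4$ on arcs that follow the cyclic order $A,B,C,D$, $\omega=-1/4$ on their reverses, and $\omega=0$ within parts. In all other cases, put $\omega=0$.

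\begin{lemma}
With these definitions, $(H,\T)$ is a frame.
\end{lemma}
\begin{proof}
Each vertex misses only $o(n)$ cut edges, so almost all of the choices below have every cut edge they need. Property (F1) is immediate. Every edge is in $n/2+o(n)$ triangles of $\T$, so $w=2/n$ gives (F4).

An edge of $H_1$ is opposite to almost every edge of $H_2$ in a tetrahedron, and vice versa. This gives (F2) for the edges within sides. Two vertices in the same component of $H_i$ are joined by ample families of walks of both lengths 3 and 4, unless that side is bipartite, in which case only the length of the correct parity is available. For two cut edges in the same class, we can therefore find walks $a_0\dots a_k$ in $H_1$ and $b_0\dots b_k$ in $H_2$ of equal length joining their ends. The edges $a_ib_i$ form a chain.

For (F3), the conditions on the values of $\omega$ are clear. Given a cycle to fill, attach a triangle with a new apex on the opposite side to each edge within a side. What remains is a cycle $a_1b_1\dots a_kb_k$ that alternates between $V_1$ and $V_2$.

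Suppose that some side, say $V_1$, is not split. Join a new vertex $a\in V_1$ to all the $b_i$. Fill each 4-cycle $ab_{i-1}a_ib_i$ with a path of length 3 or 4 from $a$ to $a_i$ in $H_1$, whose vertices are all joined to $b_{i-1}$ and $b_i$.

Now suppose that both sides are split. For an alternating cycle $x_1x_2\dots$, a \emph{collar} consists of the triangles $x_ix_{i+1}x_i'$ and $x_i'x_{i+1}x_{i+1}'$, where $x_i'$ is in the same part as $x_i$. Attach a collar with new vertices $x_i'$. The cycle that remains consists of new vertices, so we can require any chords that lie within a part or across the cut.

If that cycle has length at least 6, then, since its $\omega$-sum is $0$ or $\pm1$, it has consecutive vertices $x,y,x',y'$ with $x$ and $x'$ in the same part. The triangles $xyx'$ and $xx'y'$ shorten it by two. We eventually reach a 4-cycle. If its sum is $0$, two opposite vertices lie in the same part, and that diagonal completes the disk. Otherwise it visits $A,B,C,D$ in one of the two directions. Two such 4-cycles of opposite directions are joined by another collar, which completes the annulus.
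\end{proof}

\subsection{The prescribed faces}

Each exceptional vertex will be assigned to a side, and also to a part when both sides are bipartite. For a cut with $c$ edges and sides of size $n/2+o(n)$, let $f=2m/3-c$. Define the \emph{credit} of $v\in U$ by
$$\kappa(v)=\tfrac13\bigl(\deg v-\tfrac{3n}{4}\bigr)+\mu(v)\geq0,$$
where $\mu(v)$ counts the ordinary non-neighbors of $v$ across the cut. We have
\begin{equation}\label{eq-credit}
f=\frac13\sum_{v\in V(G)}\Bigl(\deg v-\frac{3n}{4}\Bigr)+\Bigl(\frac{n^2}{4}-c\Bigr)\geq\sum_{v\in U}\kappa(v).
\end{equation}
This inequality is where the exact degree condition enters. If $v$ has $a+o(n)$ neighbors on its own side and $b+o(n)$ on the other, then
\begin{equation}\label{eq-kappa}
\kappa(v)=\frac n4+\frac a3-\frac{2b}3+o(n).
\end{equation}

In addition to the boundaries of the bands, $\PP$ will contain the following triangles, chosen in order so that no edge of $H$ is used twice.
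\begin{enumerate}
\item[(i)] For each edge $uv$ within $U$, two faces $[u,v,x]$ and $[v,u,x']$, where $x$ and $x'$ are ordinary vertices in a common part. No edge from $U$ to an ordinary vertex is used twice in this stage.
\item[(ii)] For each stray edge $xy$, two faces $[x,y,z]$ and $[y,x,z']$ whose other edges are in $H$.
\item[(iii)] For each $v\in U$, faces $[v,x,y]$ with $xy\in E(H)$ that complete the link of $v$ to a spanning cycle.
\item[(iv)] Possibly $o(n^2)$ uncut triangles of $H$.
\end{enumerate}
In (i), a greedy choice works as long as the chosen part contains $\Omega(n)$ common neighbors of $u$ and $v$. In (ii) and (iv), we use Lemma~\ref{lem-greedy}. Stages (i) and (iii) put each ordinary vertex on $O(|U|)$ faces, so the used edges of $H$ always form a sparse graph.

At an ordinary vertex, every nontrivial component of the link involves an edge of $H$. That edge lies on only one prescribed face, so the component is a path. Thus (P1) and (P2) will hold.

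After stage (i), the link of $v\in U$ consists of isolated ordinary vertices and $o(n)$ paths $x\to u\to x'$. We call these \emph{items}. Each item belongs to the part containing its ends. In stage (iii), we must arrange the items cyclically so that consecutive items are joined by unused edges of $H$.

\subsection{At most one bipartite side}

Assign each exceptional vertex to a side in which it has the fewest ordinary neighbors, and define $f$ and $\kappa$ for the resulting cut. Note that $f=o(n^2)$. Each exceptional vertex has at least $3n/8-o(n)$ neighbors on the opposite side, so two on the same side have $\Omega(n)$ common neighbors there. We can therefore choose all faces in (i) to cross the cut. In (ii), take $z$ and $z'$ in a common part of the opposite side.

For (iii), suppose that $v$ has $a$ \emph{near} items on its own side and $b$ \emph{far} items on the other. Then
$$a\geq n/4-o(n),\qquad b\geq a-o(n),\qquad b\geq3n/8-o(n).$$
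We first make the numbers of near and far items equal.

Suppose that $b\geq a$. The unused edges of $H$ among the single-vertex far items have minimum degree at least $b-n/4-o(n)$. A graph with $k$ vertices and minimum degree $d$ can be covered by at most $\max(1,k-2d)$ disjoint paths, as one sees by adding universal vertices and applying Dirac's theorem. Hence we can merge the far items into at most $n/2-b+o(n)\leq n/8+o(n)$ paths. Breaking some of the added edges leaves exactly $a$ far items.

Suppose instead that $b<a$. Then $a\geq3n/8-o(n)$, so we can greedily merge $a-b=o(n)$ disjoint pairs of single-vertex near items along unused edges. This creates $o(n)$ uncut faces, whereas \eqref{eq-kappa} gives $\kappa(v)\geq n/12-o(n)$.

Now order the far items cyclically, and put one near item in each gap. Each near item fits all but $o(n)$ gaps, and each gap accepts all but $o(n)$ near items, so Hall's theorem provides such an assignment.

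When both sides are split, take the far items of each part consecutively. Before applying Hall's theorem, fill the two gaps between the far parts with near items from a common part. The sum of $\omega$ around the link is then $0$. It is also $0$ on the arcs of $H$ in each pair of faces from (ii), and on any uncut triangle. Thus (P3) holds.

By \eqref{eq-credit}, we have so far prescribed at most $f$ uncut faces, and strictly fewer unless $f=0$. A side that is not bipartite contains $\Omega(n^3)$ triangles of $H$. Use them in (iv) to bring the number of uncut faces to exactly $f$.

It remains to check (P4). Given $L$ as in (P4), restore the bands and apply Proposition~\ref{prop-cut} to $G-L$. Its embedding has $f$ uncut faces, so exactly two thirds of the edges of $L$ are cut edges. Write $\mathbf e_0$ for the unit vector of the class within sides, and $\mathbf e_{ST}$ for that of the class joining components $S$ and $T$. By \eqref{eq-six}, $\ell(L)$ is an integer combination of the vectors $2\mathbf e_0+4\mathbf e_{ST}\in\Lambda$ and of differences $\mathbf e_{ST}-\mathbf e_{S'T}$, where $S,S'$ are the halves of a split side and $T$ is a component on the other side.

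If $T$ is not bipartite, choose a triangle $b_1b_2b_3$ in $T$, an edge $aa'$ in $S$, and a vertex $c$ in $S'$. The six triangles
$$cb_1b_3,\quad b_1b_3a,\quad b_1aa',\quad b_1b_2a',\quad b_2a'b_3,\quad b_2b_3c$$
form a handle between $cb_1b_2$ and $aa'b_3$, with vector $2\mathbf e_0+3\mathbf e_{ST}+\mathbf e_{S'T}$. There are $\Omega(n^6)$ such handles, so $\mathbf e_{ST}-\mathbf e_{S'T}\in\Lambda$. This proves (P4) unless one side is split and the other is bipartite.

\medskip\noindent\emph{The parity condition.}
Suppose that $V_1$ is split into $A$ and $C$, and that $V_2$ is bipartite with halves $B$ and $D$. Consider an octahedron with poles in $A$ and $C$ and equator in $H_2$. Removing two opposite faces gives a handle with vector $2\mathbf e_0+2\mathbf e_{AH_2}+2\mathbf e_{CH_2}$, and again there are $\Omega(n^6)$ of these. So it suffices to ensure that $L$ has an even number of edges between $A$ and $V_2$.

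Define $\psi$ to be $1$ on the arcs of $H$ from $A$ to $A$, from $B$ to $A$, and from $A$ to $D$, and $0$ on all other arcs. Its sum on each oriented triangle of $\T$ is even. Its sum on the two arcs of an edge is odd exactly when the edge joins $A$ to $V_2$. Consequently, the number of such edges in $H-L$ has the same parity as the sum of $\psi$ over $\PP$. We only need to show that $\PP$ can be chosen with either parity.

If $f>0$, then stage (iv) contains at least one triangle. Taking the last one in $A$ contributes 3, and taking it in $C$ contributes 0.

If $f=0$, then \eqref{eq-credit} shows that the cut is complete and balanced and that $G$ is $3n/4$-regular. So $G[V_1]$ is $n/4$-regular on $n/2$ vertices, and any two of its nonadjacent vertices have a common neighbor. Before making any other choices, take nonadjacent ordinary vertices $a\in A$ and $c\in C$ and a common neighbor $v\in V_1$, and declare $v$ exceptional.

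Choose ordinary $b_1,b_2,b_3\in B$ and $d\in D$. Keep these four vertices, $a$, and $c$ out of the bands and stage (i), and reserve the eight edges from $\{a,c\}$ to $\{b_1,b_2,b_3,d\}$. Start the link of $v$ with the far items $b_1\to a\to b_2$ and $b_3\to c\to d$, and then proceed as above. Exchanging $a$ and $c$ in this link gives another valid choice of $\PP$, and changes the contribution of these four arcs to $\psi$ from 1 to 2.

\subsection{Two bipartite sides}

Here we choose $U$ more carefully, which does not affect the preceding description of the frame. The graph $G$ differs in at most $\xi^3n^2$ pairs from a balanced complete 4-partite graph, where $n^{-1/3}\leq\xi=o(1)$. Declare a vertex ordinary if its neighborhood differs from the complement of some part in at most $\xi n$ vertices, and assign it to that part. Assign each exceptional vertex to a part in which it has the fewest ordinary neighbors. Only $O(\xi^2n)$ vertices are exceptional or change parts.

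For $j=1,2,3$, let \emph{cut $j$} separate $W_0\cup W_j$ from the other two parts, and define $f_j$ and $\kappa_j$ accordingly. A face has \emph{type $j$} if two of its vertices lie in some $W_i$ and the third lies in $W_{i+j}$. We will use no face within a single part, so the faces of type $j$ are exactly those left uncut by cut $j$.

Our goal is to prescribe exactly $f_j$ faces of each type $j$. Then Proposition~\ref{prop-cut} shows that each of the three cuts contains two thirds of any $L$ as in (P4). By \eqref{eq-six}, $\ell(L)$ is a multiple of $(2,2,2)\in\Lambda$, as required. Property (P3) is trivial, and stage (iv) is not needed.

Call $v\in U$ \emph{$j$-rich} if $\kappa_j(v)\geq2|U|$. The number of neighbors of $v$ in its own part, plus its number of non-neighbors in the other parts, is at least $(1-o(1))\xi n$. Hence either $\deg v-3n/4=\Omega(\xi n)$, or $v$ has $\Omega(\xi n)$ non-neighbors in some other part. Since $|U|=O(\xi^2n)$, every exceptional vertex is $j$-rich for at least two values of $j$.

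In stage (i), we can ensure that the faces on $uv$ have type $j$ only if $u$ or $v$ is $j$-rich. Say that $u\in W_0$. If $v\notin W_0$, define $j$ by $v\in W_j$. Otherwise, choose $j$ so that $u$ is rich for both other indices. In either case, any apex outside $W_0\cup W_j$ is acceptable. If $u$ and $v$ have fewer than $n/10$ common neighbors there, then one of them has $\Omega(n)$ non-neighbors across cut $j$ and is $j$-rich. They have at least $n/2$ common neighbors in all, so at least $n/10$ lie in $W_j$, and we use those. Charge each face of type $j$ from this stage to a $j$-rich endpoint. Each vertex is charged at most $2|U|$ times.

Now consider stage (iii) for a vertex $v\in W_i$, and let $b_j$ be its number of items in $W_{i+j}$. For $j\neq0$, we have
$$b_0\leq b_j+o(n)\quad\text{and}\quad n/8-o(n)\leq b_j\leq n/4+o(n),$$
and $b_0+b_1+b_2+b_3\geq3n/4-o(n)$. For $\{j,k,l\}=\{1,2,3\}$, put
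$$\theta_j(v)=\max(0,\;b_0+b_j-b_k-b_l+1).$$
Then $\theta_1+\theta_2+\theta_3\leq2b_0$. Indeed, according to whether one, two, or three terms are positive, this reduces to $b_j+1\leq b_0+b_k+b_l$, to $b_l\geq1$, or to $b_0+3\leq b_1+b_2+b_3$.

\begin{lemma}\label{lem-link}
For any integers $x_j\geq\theta_j(v)$ with $x_1+x_2+x_3=2b_0$, the link of $v$ can be completed using exactly $x_j$ further faces of type $j$ for each $j$, and no face within a part.
\end{lemma}
\begin{proof}
Form a multigraph on $\{0,1,2,3\}$ with $x_j$ edges $0j$ and $x_j-(b_0+b_j-b_k-b_l)\geq1$ edges $kl$. Each vertex $j$ has degree $2b_j$. An Euler tour gives a cyclic pattern of parts with the correct numbers of items and faces.

Place the items according to this pattern. Suppose that two consecutive items are not joined by an unused edge of $H$. One of them belongs to a part with $\Omega(n)$ items. For all but $o(n)$ other items of that part, exchanging the two makes all four affected adjacencies valid. Such an exchange reduces the number of invalid adjacencies, so we can remove them all.
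\end{proof}

If $\theta_j(v)>0$, then \eqref{eq-kappa} gives
$$\kappa_j(v)-\theta_j(v)=\frac n4-\frac{2b_0+2b_j-b_k-b_l}{3}+o(n)\geq\frac n{12}-o(n).$$
So in every case, $\theta_j(v)$ plus the number of faces of type $j$ charged to $v$ is at most $\kappa_j(v)$. By \eqref{eq-credit}, the faces of type $j$ from stage (i) and the lower bounds $\theta_j(v)$ add up to at most $f_j$.

The remaining types can be chosen freely. This is so for each arc of a stray edge in stage (ii), by the choice of its apex. By Lemma~\ref{lem-link}, it is also so for the $2b_0-\theta_1-\theta_2-\theta_3$ remaining faces of these types at each exceptional vertex.

Finally, each face that has a type contains exactly one arc within a part, and every such arc is prescribed. Each edge between different parts lies in exactly two of the three cuts, so the number of arcs within parts is $f_1+f_2+f_3$. We can therefore distribute the free choices so that exactly $f_j$ faces have type $j$, for each $j$.

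\begin{proof}[Proof of Theorem~\ref{thm-main}]
If one of the formulas failed for arbitrarily large graphs of minimum degree at least $3n/4$, some subsequence of the counterexamples would either satisfy \eqref{eq-far} or be extremal. Section~\ref{sec-good} rules out the first possibility. In the second, we have constructed a frame and an admissible set of faces, so Theorem~\ref{thm-complete} and Section~\ref{sec-crosscaps} give an embedding that attains the Euler bound. The second assertion follows from Proposition~\ref{prop-sharp}.
\end{proof}

\section{Concluding Remarks}

Stated in terms of complements, Theorem~\ref{thm-main} says that if $n$ is large and $F\subseteq K_n$ has maximum degree at most $n/4-1$, then
$$\gamma(K_n-F)=\left\lceil\frac{(n-3)(n-4)-2|E(F)|}{12}\right\rceil.$$
For large $n$, this contains the genus formulas for the complete graphs, the octahedral graphs, and all complements of matchings. It also gives $\gamma(K_n-C_n)=\lceil(n^2-9n+12)/12\rceil$, as well as the genus of every large complete multipartite graph with no part larger than $n/4$.

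The completion theorem is not restricted to graphs of high minimum degree.

\begin{corollary}
Fix $\tau>0$. Suppose that any six vertices of $G$ have $\Omega(n)$ common neighbors and that every edge lies in $(\tau+o(1))n$ triangles. Then $G$ attains both Euler bounds for large $n$. In particular, for fixed $0<p<1$, the random graph $G(n,p)$ attains both bounds with high probability.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop-oneclass}. Property (F1) is immediate, chains of length 2 give (F2), cones give (F3), and $w=1/(\tau n)$ gives (F4).
\end{proof}

This makes the asymptotic formulas of~\cite{AG,RT} exact for constant $p$. It also covers $K_n-F$ whenever $F$ has maximum degree $o(n)$, so the results on matchings and on White's problem do not depend on Theorem~\ref{thm-dp}.

Some lower bound on $n$ is necessary in Theorem~\ref{thm-main}, since $K_7$ does not embed in the Klein bottle. Our proof gives no useful estimate for $n_0$. Finding all of the small exceptions, even among the graphs $K_n-C_n$, remains open.

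\end{document}
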